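\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\p}{\mathfrak p}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator*{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{The $L^4$ norm of a Hilbert--Maass form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main result}

Berry \cite{Berry} proposed that the highly excited states of a chaotic system
should resemble Gaussian random waves. If so, their $L^p$ norms should hardly
grow with the eigenvalue. Local analysis cannot detect this. An $L^2$-normalized
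eigenfunction of frequency $t$ on a compact surface has $L^4$ norm $O(t^{1/8})$
by a theorem of Sogge \cite{Sogge}, and on the round sphere this is attained.
For Hecke--Maass forms on arithmetic surfaces, Iwaniec and Sarnak \cite{IS},
\cite{Sarnak} conjectured that every $L^p$ norm over a compact set is
$O(t^{\varepsilon})$.

The case $p=4$ has received the most attention, because Watson's formula
\cite{Watson} turns it into a moment of triple product $L$-functions. Along these
lines Luo \cite{Luo} proved the conjectured bound for dihedral forms, Buttcane
and Khan \cite{BK} found an asymptotic formula under the Lindel\"of hypothesis,
and Humphries and Khan \cite{HK} reached the exponent $3/152$ unconditionally.
Ki \cite{Ki} then settled the case $p=4$ for $SL_2(\Z)$ by working directly with
the Fourier expansion. Fischer \cite{Fischer} has since proved an analogue in the
depth aspect, and a recent preprint of Zhu \cite{Zhu} refines Ki's bound to an
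asymptotic formula.

These results concern surfaces, and much less is known in higher rank. The
simplest irreducible examples are the Hilbert modular varieties, which are
quotients of a product $\HH^d$ of upper half-planes. A form now has $d$ spectral
parameters, and their product $T$ measures its complexity. The local bound for
the $L^4$ norm over a compact set is $T^{1/8}$; see Marshall \cite{Marshall} for
local bounds in higher rank. Blomer, Harcos, Maga and Mili\'cevi\'c \cite{BHMM}
and Assing \cite{Assing} bounded the sup norm of a newform by
$T^{5/12+\varepsilon}$, which gives $T^{5/24+\varepsilon}$ for the $L^4$ norm over
the whole variety. We know of no better estimates when $d\geq 2$.

Here we prove the $L^4$ conjecture on every Hilbert modular variety. Let $F$ be
a totally real field of degree $d$ with adele ring $\A$, let $U$ be a compact
open subgroup of $GL_2(\A_{\mathrm{fin}})$, and put
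\begin{equation}
 X=GL_2(F)\backslash GL_2(\A)/(\R_{>0}SO(2))^d\,U .
\end{equation}
This is a finite union of congruence quotients of $\HH^d$, with measure
$d\mu=\prod_j y_j^{-2}dx_j\,dy_j$. By a Hecke--Maass cusp form on $X$ we mean a
function $\phi$ on $X$ that lies in an irreducible cuspidal automorphic
representation $\pi$ of $GL_2(\A)$. Its Laplace eigenvalue in the $j$-th variable
is written $\frac14+t_j^2$, and we set
\begin{equation}\label{eq:T}
 T_j=2+|t_j|,\qquad T=T_1\cdots T_d .
\end{equation}

\begin{theorem}\label{thm:main}
Let $\phi$ be a Hecke--Maass cusp form on $X$ with $\|\phi\|_2=1$. Then for every
$\varepsilon>0$,
\begin{equation}
 \int_X|\phi|^4\,d\mu\ll T^{\varepsilon},
\end{equation}
with an implied constant depending only on $F$, $U$ and $\varepsilon$.
\end{theorem}

Remarks. The theorem is unconditional, and it is sharp up to $T^\varepsilon$
since $X$ has finite volume. Nothing is assumed about the class number or about
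the relative sizes of the $t_j$. Some of the $t_j$ may be bounded or exceptional,
and $\phi$ need not be a newform.

For $d\geq2$, Selberg's arithmeticity theorem \cite{Selberg} and Serre's solution
of the congruence subgroup problem \cite{Serre} show that every noncompact
irreducible quotient of $\HH^d$ of finite volume is finitely covered by a
component of some $X$. Our argument needs a cusp, and it does not apply to
compact quotients.

By H\"older's inequality, $\|\phi\|_p=T^{o(1)}$ for $1\leq p\leq4$. For newforms,
interpolation with the sup norm bound gives
$\|\phi\|_p\ll T^{\frac5{12}-\frac5{3p}+\varepsilon}$ for $p\geq4$.

The fourth moment of $\phi$ is the squared $L^2$ norm of the restriction of
$\phi\otimes\phi$ to the diagonal in $X\times X$, and expanding this restriction
spectrally gives a mean value of $L$-functions. Let $\mathcal C$ be the set of
cuspidal representations of $PGL_2(\A)$ that are unramified at every finite place
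and have an $O(2)$-fixed vector at every real place. Write $r_j(\sigma)$ for the
spectral parameters of $\sigma\in\mathcal C$.

\begin{corollary}\label{cor:triple}
For $\pi\in\mathcal C$ with spectral parameters $t_1,\dots,t_d$, we have
\begin{equation}
 \sum_{\substack{\sigma\in\mathcal C\\ |r_j(\sigma)|\leq 2T_j\ (1\leq j\leq d)}}
 L(\tfrac12,\pi\times\pi\times\sigma)\ll_{F,\varepsilon}T^{2+\varepsilon}.
\end{equation}
\end{corollary}

The terms are nonnegative and the range of summation has Plancherel measure
$\asymp T^2$, so this is the Lindel\"of hypothesis on average.

The plan of the proof is due to Ki \cite{Ki}. One integrates the fourth power of
the Fourier expansion over a Siegel set, finds all the cancellation in an
integral of four Bessel functions, and uses only the fourth moment of the
coefficients. Ki treats the Bessel functions by asymptotic expansion, dividing
the Fourier series into ranges according to the distance from the turning point.
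Over $F$, a quadruple of frequencies can be in a different range, with a
different pattern of signs, at each real place. Moreover the embeddings of the
frequencies, and their differences, can be arbitrarily small. We therefore prove
a single estimate valid in all ranges (Proposition \ref{prop:four}), which can
simply be multiplied over the places. This is the new ingredient. We view the
product of the four Bessel functions as one coordinate of a solution of a first
order system of size $16$. The determinant of this system turns out to be a
monomial (Lemma \ref{lemma:matrix}), and as a result we can integrate by parts
straight through the turning points.

Sections \ref{sec:background} and \ref{sec:RS} contain the arithmetic input,
which is standard. Proposition \ref{prop:four} is proved in Section
\ref{sec:bessel}. In Section \ref{sec:mean} we derive from it an inequality for
Fourier series with arbitrary coefficients (Theorem \ref{thm:mean}), and then
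Theorem \ref{thm:main}. Corollary \ref{cor:triple} is deduced in Section
\ref{sec:L}.

\section{Background on Hilbert--Maass forms}\label{sec:background}

We embed $F$ in $\R^d$. For $m\in\R^d$ we write $Nm=m_1\cdots m_d$ and
$\|m\|=\max_j|m_j|$. As usual $e(x)=e^{2\pi ix}$,
$n(x)=\left(\begin{smallmatrix}1&x\\&1\end{smallmatrix}\right)$ and
$a(y)=\left(\begin{smallmatrix}y&\\&1\end{smallmatrix}\right)$. Implied constants
may depend on $F$, $U$ and $\varepsilon$.

Shrinking $U$ multiplies integrals over $X$ by a constant, so we may suppose
that $U=\prod_vU_v$ is a principal congruence subgroup. The dimension of
$\pi_v^{U_v}$ is bounded in terms of $U_v$ alone \cite{Bernstein}. Hence the
functions on $X$ that lie in $\pi$ form a space of bounded dimension, which has
an orthonormal basis of pure tensors. By the triangle inequality it suffices to
prove Theorem \ref{thm:main} when $\phi$ is a pure tensor, and we assume this
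from now on.

Blomer and Brumley \cite{BB} showed that every local component of $\pi$ is
$\theta$-tempered with $\theta=7/64$. In particular we may take each $t_j$ in the
set
\begin{equation}
 \mathcal T=[0,\infty)\cup i[0,\theta],
\end{equation}
and at an unramified prime the Hecke eigenvalues satisfy
\begin{equation}\label{eq:theta}
 |\lambda(\p^k)|\leq(k+1)(N\p)^{k\theta}.
\end{equation}

Each component of $X$ is covered by finitely many Siegel sets, one for each cusp
(see Chapter I of \cite{Freitag}). Moving each cusp to infinity by an element of
$GL_2(F)$, we can state this as follows. There are a finite set
$\mathcal G\subset GL_2(\A_{\mathrm{fin}})$, a compact set $\Omega\subset\R^d$,
and constants $Y_0>0$, $B>1$, all depending only on $F$ and $U$, such that $X$ is
covered by the images of the sets
\begin{equation}\label{eq:siegel}
 \{n(x)a(y)g:\ x\in\Omega,\ y\in[Y,BY]^d\},\qquad
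 g\in\mathcal G,\quad Y=Y_0,\,2Y_0,\,4Y_0,\dots .
\end{equation}
The coordinates $y_j$ can be taken comparable to one another because of
Dirichlet's unit theorem.

Let $\psi$ be the standard character of $F\backslash\A$, equal to $e(x)$ at each
real place. Fix a finite set $S$ of finite places outside of which $\psi_v$ is
unramified, $U_v=GL_2(\mathcal O_v)$, and $g_v\in U_v$ for all $g\in\mathcal G$.
For $t\in\mathcal T$ and real $u\neq0$, define
\begin{equation}
 w_t(u)=(\cosh\pi t)^{1/2}K_{it}(|u|).
\end{equation}
This function is real and even, and $\int_0^\infty w_t(u)^2du=\pi^2/4$ for every
$t$. The Whittaker function of $\phi$ factors as $\rho\prod_vW_v$ with
$\rho\in\mathbb C$, where the local factors are normalized as follows.
\begin{itemize}
\item At the $j$-th real place, $W_v(a(y))=\pm|y|^{1/2}w_{t_j}(2\pi y)$, with a
sign depending only on that of $y$.
\item For $v\in S$, we have $\int_{F_v^\times}|W_v(a(y))|^2d^\times y=1$. Recall
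that this integral defines the invariant inner product on $\pi_v$.
\item For finite $v\notin S$, corresponding to the prime $\p$, we have
$W_v(a(y))=|y|_v^{1/2}\lambda(\p^k)$ if $y$ has valuation $k\geq0$, and
$W_v(a(y))=0$ if $y$ is not integral.
\end{itemize}
For $g\in\mathcal G$, the Fourier expansion of $\phi$ then reads
\begin{equation}\label{eq:fourier}
 \phi(n(x)a(y)g)=(Ny)^{1/2}\sum_{m\in F^\times}c(m)\,e(m\cdot x)
 \prod_{j=1}^dw_{t_j}(2\pi m_jy_j),
\end{equation}
where, by the product formula,
\begin{equation}\label{eq:c}
 |c(m)|=|\rho|\prod_{v<\infty}|m|_v^{-1/2}\,|W_v(a(m)g_v)| .
\end{equation}

Let $v\in S$. The translate $W_v(\,\cdot\,g_v)$ is a unit vector fixed by
$g_v^{-1}U_vg_v$. It is thus fixed by $n(x)$ for all small $x$, which forces
$W_v(a(y)g_v)=0$ unless $|y|_v\ll1$. Proposition 3.2.3 of \cite{MV} states that a
Whittaker function $W$ in a $\theta$-tempered unitary representation satisfies
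$W(a(y))\ll_\varepsilon\mathcal S(W)|y|_v^{1/2-\theta-\varepsilon}$, where
$\mathcal S$ is a Sobolev norm. That norm is bounded on unit vectors fixed by a
given open subgroup. Since $\theta<1/8$, we obtain
\begin{equation}\label{eq:ramified}
 |y|_v^{-1/2}\,W_v(a(y)g_v)\ll|y|_v^{-1/8}.
\end{equation}

Define a multiplicative function $\lambda^*$ on integral ideals by
$\lambda^*(\p^k)=|\lambda(\p^k)|$ for $\p\notin S$ and
$\lambda^*(\p^k)=(N\p)^{k/8}$ for $\p\in S$. We have shown that there is an
integral ideal $\mathfrak n$, supported on $S$ and independent of $\phi$, such
that $c(m)=0$ unless $m\in\mathfrak n^{-1}$, and
\begin{equation}\label{eq:cbound}
 c(m)\ll|\rho|\,\lambda^*(m\mathfrak n).
\end{equation}

\section{Rankin--Selberg estimates}\label{sec:RS}

All that we use about the coefficients is contained in the next statement.

\begin{proposition}\label{prop:coefficients}
Suppose that $\|\phi\|_2=1$, and let $c(m)$ be as in \eqref{eq:fourier}. Then for
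all $\eta,\varepsilon>0$,
\begin{equation}\label{eq:coefficients}
 \sum_{m\neq0}\frac{|c(m)|^4}{|Nm|\,\|m\|^{\eta}}\ll_{\eta,\varepsilon}T^\varepsilon .
\end{equation}
\end{proposition}

We begin with the size of $\rho$. With our normalizations, the Rankin--Selberg
method (see Lemma 2.2.3 of \cite{MV}) gives
\begin{equation}
 \|\phi\|_2^2=C\,|\rho|^2\Res_{s=1}L^S(s,\pi\times\widetilde\pi),
\end{equation}
where $C>0$ is independent of $\pi$, and $L^S$ is the Euler product over the
finite places outside $S$. The omitted Euler factors are $\asymp1$ at $s=1$, and
the finite conductor of $\pi$ is bounded in terms of $U$. The bounds of Iwaniec
and of Hoffstein and Lockhart \cite{HL}, which are proved over totally real
fields in Lemma 3 of \cite{BH}, state that
\begin{equation}\label{eq:HL}
 T^{-\varepsilon}\ll\Res_{s=1}L(s,\pi\times\widetilde\pi)\asymp L(1,\Ad\pi)
 \ll T^\varepsilon .
\end{equation}
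Therefore
\begin{equation}\label{eq:rho}
 \rho\ll T^\varepsilon .
\end{equation}

The following lemma is well known over $\Q$; compare Lemma 3.6 of \cite{GRS}. We
include a proof, in the manner of Xiannan Li \cite{Li}.

\begin{lemma}\label{lemma:fourth}
For all $\eta,\varepsilon>0$ we have
$\sum_{\mathfrak a}\lambda^*(\mathfrak a)^4(N\mathfrak a)^{-1-\eta}
\ll_{\eta,\varepsilon}T^\varepsilon$.
\end{lemma}

\begin{proof}
The sum is an Euler product, whose factors at $S$ are bounded. For $\p\notin S$,
the powers $\p^k$ with $k\geq2$ contribute $O((N\p)^{-9/8})$ by \eqref{eq:theta}.
Hence the sum is $\ll e^{\Sigma}$, where
\begin{equation}
 \Sigma=\sum_{\p\notin S}\frac{|\lambda(\p)|^4}{(N\p)^{1+\eta}} .
\end{equation}
By Gelbart and Jacquet \cite{GJ}, $\Pi=1\boxplus\Ad\pi$ is an isobaric sum of
unitary cuspidal representations, and its Hecke eigenvalue at $\p\notin S$ is
$|\lambda(\p)|^2$. The function $Z(s)=L^S(s,\Pi\times\widetilde\Pi)$ is thus a
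product of partial Rankin--Selberg $L$-functions of total degree $16$, with
analytic conductors $T^{O(1)}$. The Dirichlet series $-Z'/Z$ has nonnegative
coefficients, and its coefficient at $\p$ is $|\lambda(\p)|^4\log N\p$. We apply
the Hadamard factorization (Theorem 5.6 of \cite{IK}) at $s=1+\eta$ and take real
parts. The zeros contribute with a favorable sign. The poles and the missing
Euler factors contribute $O_\eta(1)$, and the conductors and gamma factors
contribute $O_\eta(\log T)$. This gives
\begin{equation}
 \sum_{\p\notin S}\frac{|\lambda(\p)|^4\log N\p}{(N\p)^{1+\eta}}
 \leq-\frac{Z'}{Z}(1+\eta)\ll_\eta\log T .
\end{equation}
We use this for $N\p>z:=2+\log T$, and we use \eqref{eq:theta} for $N\p\leq z$.
The result is $\Sigma\ll_\eta z^{7/16}+(\log T)/\log z$, which is $o(\log T)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coefficients}]
Nonzero elements of $\mathfrak n^{-1}$ satisfy $|Nm|\gg1$, and so $\|m\|\gg1$. If
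two of them generate the same ideal and both have $\|m\|\leq H$, where $H\geq2$,
then their ratio is a unit all of whose conjugates are $O(H^d)$. There are
$O((\log H)^{d-1})$ such units. It follows that $\sum\|m\|^{-\eta/2}\ll_\eta1$,
where $m$ runs over the elements with $m\mathfrak n$ equal to any given integral
ideal $\mathfrak a$. Also $\|m\|^{-\eta/2}\leq|Nm|^{-\eta/(2d)}$. By
\eqref{eq:cbound}, the left side of \eqref{eq:coefficients} is therefore
\[
 \ll_\eta|\rho|^4\sum_{\mathfrak a}
 \frac{\lambda^*(\mathfrak a)^4}{(N\mathfrak a)^{1+\eta/(2d)}} .
\]
Now apply \eqref{eq:rho} and Lemma \ref{lemma:fourth}.
\end{proof}

\section{Exercises with Bessel's equation}\label{sec:bessel}

In this section we work at a single real place. Let $t\in\mathcal T$, and put
\begin{equation}
 \tau=2+|t|,\qquad\nu(u)=\max(1,|u|^{-1/8}).
\end{equation}
Given real numbers $a=(a_1,a_2,a_3,a_4)$ with $a_1+a_2+a_3+a_4=0$, we write
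\begin{equation}\label{eq:h}
 h_1=a_1+a_2,\qquad h_2=a_1+a_3,\qquad h_3=a_1+a_4,\qquad M=\max_k|a_k|,
\end{equation}
and
\begin{equation}\label{eq:E}
 E_\tau(a)=\frac{\exp(-M/(10\tau))}{(1+|h_1|)(1+|h_2|)(1+|h_3|)} .
\end{equation}
Permuting the $a_k$ permutes the $|h_r|$, so $E_\tau$ is a symmetric function.
Fix $B_1>1$ and a smooth function $\omega$ supported in $[1,B_1]$. Implied
constants in this section depend on these two choices only.

\begin{proposition}\label{prop:four}
For all $t\in\mathcal T$ and all nonzero real $a_1,\dots,a_4$ with sum zero,
\begin{equation}\label{eq:four}
 I_t(a):=\int_0^\infty\omega(y)\prod_{k=1}^4w_t(a_ky)\,dy
 \ll(\log\tau)\,E_\tau(a)\prod_{k=1}^4\nu(a_k).
\end{equation}
\end{proposition}

Remark. The three planes $h_r=0$ reflect the fact that four points on a circle
about the origin can sum to zero only if they form two antipodal pairs. The same
fact underlies Zygmund's $L^4$ bound on the torus \cite{Zygmund}.

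We prepare for the proof with two lemmas. The first records the size of $w_t$.
No information about its phase is needed.

\begin{lemma}\label{lemma:size}
For all $t\in\mathcal T$ we have
\begin{equation}\label{eq:crude}
 w_t(u)\ll\nu(u)\quad(u\neq0),\qquad\qquad
 w_t(u)\ll e^{-|u|/5}\quad(|u|\geq2\tau).
\end{equation}
If $t\geq1$ is real and $0<|u|\leq6B_1t$, then
\begin{equation}\label{eq:airy}
 |w_t(u)|+t^{-1}|uw_t'(u)|\ll t^{-1/4}\big(1+\big||u|-t\big|\big)^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
We may take $u>0$. For real $t\geq1$ there is the classical uniform bound
\begin{equation}\label{eq:classical}
 e^{\pi t/2}K_{it}(u)\ll(t^{4/3}+|u^2-t^2|)^{-1/4};
\end{equation}
see Section 3 of \cite{GRS} or Lemma 2.1(3) of \cite{Ki}. For any
$t\in\mathcal T$, the formula
$K_{it}(u)=\int_0^\infty e^{-u\cosh s}\cos(ts)\,ds$ shows that
$|w_t(u)|\leq e^{\pi|t|/2}K_{1/8}(u)\ll e^{\pi|t|/2-u}\nu(u)$. Since
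$1-\pi/4>1/5$, these two bounds give \eqref{eq:crude}.

The estimate for $w_t(u)$ in \eqref{eq:airy} follows from \eqref{eq:classical},
for all $u>0$. For the derivative, let $G(s)=w_t(e^s)$, so that Bessel's equation
reads
\begin{equation}\label{eq:ode}
 G''(s)=(e^{2s}-t^2)G(s).
\end{equation}
If $e^s\leq6B_1t$, then Taylor's formula on $J=[s,s+1/t]$ gives
\[
 |G'(s)|\leq2t\sup_J|G|+t^{-1}\sup_J|G''|\ll t\sup_J|G| .
\]
The exponential function varies by $O(1)$ on $J$, so the right side of
\eqref{eq:airy} changes there by at most a bounded factor. This proves
\eqref{eq:airy}.
\end{proof}

Now suppose that $t\geq1$ is real and $M\leq6t$. By \eqref{eq:ode} we have
$yV_k'(y)=A_k(y)V_k(y)$, where
\begin{equation}
 V_k(y)=\begin{pmatrix}w_t(a_ky)\\ t^{-1}a_ky\,w_t'(a_ky)\end{pmatrix},\qquad
 A_k(y)=\begin{pmatrix}0&t\\ (a_k^2y^2-t^2)/t&0\end{pmatrix}.
\end{equation}
Hence $V=V_1\otimes V_2\otimes V_3\otimes V_4$, which takes values in $\R^{16}$,
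satisfies
\begin{equation}\label{eq:system}
 yV'(y)=A(y)V(y),\qquad
 A=A_1\otimes1\otimes1\otimes1+\dots+1\otimes1\otimes1\otimes A_4 .
\end{equation}
The product in \eqref{eq:four} is the first coordinate of $V$.

\begin{lemma}\label{lemma:matrix}
Let $t\geq1$ and $M\leq6t$, and suppose that $P:=h_1h_2h_3\neq0$. Then
\begin{equation}\label{eq:det}
 \det A(y)=c_0\,t^4P^4y^{12}
\end{equation}
for an absolute constant $c_0\neq0$, and for $1\leq y\leq B_1$ we have
\begin{equation}\label{eq:inverse}
 \|A(y)^{-1}\|+\Big\|\frac{d}{dy}A(y)^{-1}\Big\|\ll\frac{t^2}{|P|}.
\end{equation}
\end{lemma}

\begin{proof}
Put $b_k=a_ky$, $H_r=h_ry$ and $p_k=(t^2-b_k^2)^{1/2}$. The eigenvalues of $A_k$
are $\pm ip_k$, so those of $A$ are the sixteen numbers
$i(\pm p_1\pm p_2\pm p_3\pm p_4)$. Thus $\det A=R^2$, where
\begin{equation}\label{eq:R}
 R=\prod_{\epsilon_2,\epsilon_3,\epsilon_4=\pm1}
 (p_1+\epsilon_2p_2+\epsilon_3p_3+\epsilon_4p_4).
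\end{equation}
This is a form of degree $8$ in the $p_k$. It is even in each of $p_2,p_3,p_4$,
and therefore also in $p_1$. Since $H_1,H_2,H_3$ are linear coordinates on the
hyperplane $\sum b_k=0$, we can regard $R$ as a form of degree $8$ in the
independent variables $t,H_1,H_2,H_3$, and it is even in $t$.

We first estimate the factors of \eqref{eq:R} in the region where all
$|b_k|\leq t/2$. There we may take $\frac{\sqrt3}2t\leq p_k\leq t$, so the five
factors with unequal numbers of plus and minus signs have absolute value
$\asymp t$. For the other three, let $q(b)=(t^2-b^2)^{1/2}$. We have
$b_1-H_2=-b_3$, $b_1-H_3=-b_4$ and $b_1-H_2-H_3=b_2$. As $q$ is even, it follows
that
\begin{equation}
 p_1+p_2-p_3-p_4=\int_0^{H_2}\!\!\int_0^{H_3}q''(b_1-s-s')\,ds'\,ds .
\end{equation}
The argument of $q''$ stays in $[-t/2,t/2]$, where $-q''\asymp1/t$. By this and
by symmetry (compare Lemma 3.1 of \cite{Ki}), the remaining three factors have
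absolute values
\begin{equation}\label{eq:small}
 \asymp\frac{|H_2H_3|}{t},\qquad\asymp\frac{|H_1H_3|}{t},\qquad
 \asymp\frac{|H_1H_2|}{t}.
\end{equation}
Hence $|R|\asymp t^2(H_1H_2H_3)^2$ throughout the region. It follows that the
polynomial $R$ is nonzero and divisible by each $H_r^2$, so that
$R/(H_1H_2H_3)^2$ is a quadratic form, even in $t$. When $t=0$ we may take
$p_k=ib_k$, and then $p_1+p_2+p_3+p_4=0$. The quadratic form thus vanishes
identically at $t=0$, and so it is a nonzero constant multiple of $t^2$. This
proves \eqref{eq:det} for all $y$.

Next suppose that $\frac1{24}\leq y\leq\frac1{12}$, so that $|b_k|\leq t/2$.
Since $|h_r|\leq12t$, the estimates above show that every eigenvalue of $A(y)$
has absolute value $\gg|P|/t^2$. With $Q_k=\operatorname{diag}(1,p_k/t)$ we have
\[
 Q_k^{-1}A_kQ_k=\begin{pmatrix}0&p_k\\-p_k&0\end{pmatrix}.
\]
Hence $Q=Q_1\otimes\dots\otimes Q_4$ conjugates $A$ to a real skew-symmetric
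matrix, which is normal. Both $Q$ and $Q^{-1}$ have bounded norm, and so
\begin{equation}\label{eq:smally}
 \|A(y)^{-1}\|\ll t^2/|P|\qquad(\tfrac1{24}\leq y\leq\tfrac1{12}).
\end{equation}

Finally, the entries of $A(y)$ are polynomials in $y$ of degree at most $2$. By
\eqref{eq:det} and Cramer's rule, the entries of $y^{12}A(y)^{-1}$ are
polynomials in $y$ of degree at most $30$. On the space of such polynomials, the
sup norm on $[\frac1{24},\frac1{12}]$ is equivalent to the $C^1$ norm on
$[1,B_1]$. Thus \eqref{eq:smally} implies \eqref{eq:inverse}.
\end{proof}

The last step is the reason for computing the determinant. It lets us estimate
$A^{-1}$ where all four Bessel functions oscillate, and then use the estimate on
an interval where any of them may have a turning point.

\begin{proof}[Proof of Proposition \ref{prop:four}]
Note that $|h_r|\leq2M$, and that $\nu(a_ky)\leq\nu(a_k)$ for $y\geq1$. If
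$M\geq2\tau$, then \eqref{eq:crude} gives $I_t(a)\ll e^{-M/5}\prod_k\nu(a_k)$,
which implies \eqref{eq:four}. If $M<2\tau$ and $|t|<1$, then $E_\tau(a)\asymp1$,
and \eqref{eq:crude} again suffices.

In the remaining case $t\geq1$ is real and $M<2\tau\leq6t$. By \eqref{eq:airy}
and H\"older's inequality,
\begin{equation}\label{eq:Vnorm}
 \int_1^{B_1}\|V(y)\|\,dy
 \ll\frac1t\max_k\int_1^{B_1}\frac{dy}{1+\big||a_k|y-t\big|}
 \ll\frac{\log\tau}{t^2}.
\end{equation}
For the last step, observe that the integrand is at most $2/t$ if
$|a_k|\leq t/(2B_1)$, and otherwise substitute $u=|a_k|y$. In particular
$I_t(a)\ll t^{-2}\log\tau$. This proves \eqref{eq:four} if some $|h_r|\leq1$,
because the denominator of \eqref{eq:E} is then $O(t^2)$.

Suppose then that all $|h_r|>1$. Let $\mathbf e$ be the row vector
$(1,0,\dots,0)$. By \eqref{eq:system} and one integration by parts,
\begin{equation}
 I_t(a)=\int_0^\infty y\,\omega(y)\,\mathbf eA(y)^{-1}V'(y)\,dy
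 =-\int_0^\infty\big(y\,\omega(y)\,\mathbf eA(y)^{-1}\big)'\,V(y)\,dy .
\end{equation}
By \eqref{eq:inverse} and \eqref{eq:Vnorm} this is
$\ll|h_1h_2h_3|^{-1}\log\tau$, as required.
\end{proof}

\section{The mean-value inequality}\label{sec:mean}

We now combine the $d$ places. The following inequality involves no arithmetic.

\begin{theorem}\label{thm:mean}
Let $\Lambda\subset\R^d$ be a lattice with $Nm\neq0$ for all nonzero
$m\in\Lambda$, and let $\Lambda^*$ be its dual. Let
$t_1,\dots,t_d\in\mathcal T$, with $T$ as in \eqref{eq:T}, and let
\begin{equation}
 f(x+iy)=(Ny)^{1/2}\sum_{0\neq m\in\Lambda}c(m)\,e(m\cdot x)
 \prod_{j=1}^dw_{t_j}(2\pi m_jy_j)
\end{equation}
be an absolutely convergent series with arbitrary complex coefficients. Then for
$B>1$ and $Y\geq Y_0>0$,
\begin{equation}\label{eq:mean}
 \int_{[Y,BY]^d}\int_{\R^d/\Lambda^*}|f|^4\,d\mu
 \ll(\log T)^{3d}\sum_{m\neq0}\frac{|c(m)|^4}{|Nm|}
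 \exp\Big(-\frac{Y\|m\|}{25T}\Big).
\end{equation}
The implied constant depends only on $\Lambda$, $B$ and $Y_0$.
\end{theorem}

\begin{lemma}\label{lemma:row}
For $a_1\in\R$ and $\tau\geq2$, and with $a_4=-a_1-a_2-a_3$, we have
\begin{equation}
 \iint_{\R^2}E_\tau(a)\,da_2\,da_3
 \ll\frac{(\log\tau)^2}{1+|a_1|}\exp\Big(-\frac{|a_1|}{70\tau}\Big).
\end{equation}
\end{lemma}

\begin{proof}
We have $7M\geq|a_1|+|h_1|+|h_2|+|h_3|$. Also $h_1+h_2+h_3=2a_1$, so the largest
of the $|h_r|$ is at least $\frac23|a_1|$. Divide the plane into three parts
according to which $|h_r|$ is largest. On each part, use the other two as
variables of integration; the Jacobian is $\pm1$. The lemma then follows from
$\int_\R e^{-|h|/(70\tau)}(1+|h|)^{-1}dh\ll\log\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
By Fatou's lemma we may suppose that $c$ has finite support. Choose a smooth
$\omega\geq0$ supported in $[1,4B]$ and equal to $1$ on $[2,2B]$. Let
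$\mathcal M$ be the left side of \eqref{eq:mean}. The factor $(Ny)^2$ in $|f|^4$
cancels the density of $d\mu$. We majorize the characteristic function of
$[Y,BY]^d$ by $\prod_j\omega(2y_j/Y)$, expand the fourth power, integrate over
$x$, and replace $y$ by $Yy/2$. Since $w_t$ is real and even, this gives
\begin{equation}\label{eq:expanded}
 \mathcal M\ll Y^d\sum_{m^{(1)}+\dots+m^{(4)}=0}
 \big|c(m^{(1)})c(m^{(2)})c(-m^{(3)})c(-m^{(4)})\big|
 \prod_{j=1}^d\big|I_{t_j}(\mathbf a_j)\big|,
\end{equation}
where the $m^{(k)}$ run over nonzero points of $\Lambda$, and
$\mathbf a_j=\pi Y\big(m_j^{(1)},\dots,m_j^{(4)}\big)$.

Put
\[
 c^*(m)=\big(|c(m)|+|c(-m)|\big)\prod_{j=1}^d\nu(\pi Ym_j).
\]
We apply Proposition \ref{prop:four} at each place, and then the inequality
$\prod_kc^*(m^{(k)})\leq\frac14\sum_kc^*(m^{(k)})^4$. The four resulting sums are
equal because $E_\tau$ is symmetric. Hence
\begin{equation}\label{eq:schur}
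 \mathcal M\ll Y^d(\log T)^d\sum_{m^{(1)}\neq0}c^*(m^{(1)})^4
 \sum_{m^{(2)},m^{(3)}\in\Lambda}\ \prod_{j=1}^dE_{T_j}(\mathbf a_j),
\end{equation}
where $m^{(4)}=-m^{(1)}-m^{(2)}-m^{(3)}$.

Since $Y\geq Y_0$, any unit cube in $\R^d$ contains $O(1)$ points of
$\pi Y\Lambda$. Moreover $E_\tau(a)$ changes by at most a bounded factor when the
$a_k$ change by $O(1)$. We may therefore bound the inner sum in \eqref{eq:schur}
by the corresponding integral over $\R^{2d}$, and this integral factors over $j$.
By Lemma \ref{lemma:row},
\begin{equation}
 \mathcal M\ll(\log T)^{3d}\sum_{m\neq0}|c(m)|^4\prod_{j=1}^d
 \frac{Y\nu(\pi Ym_j)^4}{1+\pi Y|m_j|}\exp\Big(-\frac{\pi Y|m_j|}{70T_j}\Big).
\end{equation}
Finally, $\nu(u)^4/(1+|u|)\leq1/|u|$ for all $u\neq0$. Together with $T_j\leq T$
and $\pi/70>1/25$, this gives \eqref{eq:mean}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We cover $X$ by the sets \eqref{eq:siegel}. For each $g\in\mathcal G$, the
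expansion \eqref{eq:fourier} has the form required in Theorem \ref{thm:mean},
with $\Lambda=\mathfrak n^{-1}$. The set $\Omega$ is covered by a bounded number
of fundamental domains for $\Lambda^*$. Using
$e^{-u}\ll_\varepsilon u^{-\varepsilon}$ and Proposition
\ref{prop:coefficients}, we find that the integral of $|\phi|^4$ over the set
indexed by $g$ and $Y$ is
\[
 \ll(\log T)^{3d}\Big(\frac TY\Big)^{\varepsilon}
 \sum_{m\neq0}\frac{|c(m)|^4}{|Nm|\,\|m\|^\varepsilon}
 \ll T^{3\varepsilon}Y^{-\varepsilon}.
\]
Summing over $g\in\mathcal G$ and $Y=Y_0,2Y_0,4Y_0,\dots$ gives
$\|\phi\|_4^4\ll T^{3\varepsilon}$, and $\varepsilon$ is arbitrary.
\end{proof}

\section{The $L^4$ norm and $L$-functions}\label{sec:L}

It remains to prove Corollary \ref{cor:triple}. Take
$U=\prod_vGL_2(\mathcal O_v)$. For $\sigma\in\mathcal C$, let $u_\sigma$ be a
real-valued spherical vector of norm $1$ in $L^2(X)$, and let $\phi=u_\pi$. We
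write $\xi$ for a completed $L$-function. Watson's formula \cite{Watson},
extended to number fields by Ichino \cite{Ichino}, states in this everywhere
unramified case that
\begin{equation}\label{eq:watson}
 |\langle\phi^2,u_\sigma\rangle|^2
 =C_F\frac{\xi(\frac12,\pi\times\pi\times\sigma)}
 {\xi(1,\Ad\pi)^2\,\xi(1,\Ad\sigma)},
\end{equation}
where $C_F>0$ depends only on $F$.

\begin{proof}[Proof of Corollary \ref{cor:triple}]
Write $t=t_j$ and $r=r_j(\sigma)$. Up to an absolute constant, the $j$-th real
place contributes to \eqref{eq:watson} the positive factor
\begin{equation}
 \cosh^2(\pi t)\cosh(\pi r)\prod_\pm\Gamma\Big(\frac14\pm\frac{ir}2\Big)^2
 \prod_{\pm,\pm}\Gamma\Big(\frac14\pm it\pm\frac{ir}2\Big).
\end{equation}
In particular the central values are nonnegative. By Stirling's formula this
factor is
\begin{equation}
 \asymp\frac{\exp\big(-\pi\max(0,|r|-2|t|)\big)}
 {(1+|r|)\,(1+2|t|+|r|)^{1/2}\,\big(1+\big|2|t|-|r|\big|\big)^{1/2}},
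\end{equation}
which is $\gg T_j^{-2}$ when $|r|\leq2T_j$. Applying the upper bound in
\eqref{eq:HL} to both $\pi$ and $\sigma$, we obtain
\[
 L(\tfrac12,\pi\times\pi\times\sigma)
 \ll T^{2+\varepsilon}\,|\langle\phi^2,u_\sigma\rangle|^2
\]
for every $\sigma$ in the range of summation. The $u_\sigma$ are orthonormal, so
$\sum_\sigma|\langle\phi^2,u_\sigma\rangle|^2\leq\|\phi\|_4^4$ by Bessel's
inequality. The corollary now follows from Theorem \ref{thm:main}.
\end{proof}

\end{document}
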